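\documentclass[12pt,reqno]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\n}{\nabla}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\tn}{tn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Abrikosov lattices as ground states\\ on Riemann surfaces of higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
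\maketitle

\begin{abstract}
We consider the ground state problem for the Ginzburg--Landau equations on closed hyperbolic surfaces of any genus and size. We
\begin{itemize}
\item prove that on a surface tiled by congruent equilateral triangles, with one flux quantum per vertex, the ground states for large $\kappa$ are exactly the Abrikosov lattices of a $(2,3,p)$ triangle group;
\item show that, as $\kappa\to\infty$, these surfaces have lower energy than all other surfaces of the same genus and area;
\item derive both statements from a sharp lower bound on the London and Coulomb energies of arbitrary point configurations, which is the hyperbolic counterpart of the Sandier--Serfaty conjecture.
\end{itemize}
The proofs use no computer assistance.
\end{abstract}

\section{The Ginzburg--Landau equations and vortex lattices}\label{sec:GL}

Let $X$ be a closed Riemann surface of genus $g\ge1$, with a hermitian metric $h$ of constant curvature $-k^2\le0$. For a section $\psi$ and a connection $\n_a=d-ia$ on a unitary line bundle of degree $n\ge1$, the Ginzburg--Landau equations read
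\begin{equation}\label{GLE}
-\Delta_a\psi=\kappa^2(1-|\psi|^2)\psi,\qquad d^*da=\im(\bar\psi\,\n_a\psi).
\end{equation}
They describe the critical points of
\begin{equation}\label{GLen}
\cE_\kappa(\psi,a)=\int_X|\n_a\psi|^2+|da|^2+\frac{\kappa^2}{2}(1-|\psi|^2)^2 .
\end{equation}
A \emph{ground state} is a minimizer of $\cE_\kappa$ over all pairs $(\psi,a)$ on the bundle.

Since Abrikosov's work \cite{Ab} it has been expected that the vortices of a ground state of a type II superconductor form a lattice. Chouchkov, Ercolani, Rayan and Sigal \cite{CERS} constructed solutions of \eqref{GLE} in higher genus by bifurcation from the normal state, and singled out the minimality of vortex lattices as a major open problem. We settle this problem, for large $\kappa$, on every closed hyperbolic surface into which a triangular lattice fits.

We use the following notation.
\begin{itemize}
\item $b=2\pi n/|X|$ is the mean magnetic field, and $p=6+12(g-1)/n$ is the mean vertex degree of a triangulation of $X$ with $n$ vertices.
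\item A \emph{regular triangulation} is a geodesic triangulation of $X$, not necessarily simplicial, by congruent equilateral triangles. If $g\ge2$ and there is one with $n$ vertices, then $p\ge7$ is an integer and $X=\Gamma\backslash\bH$. Here $\Gamma$ has finite index in the $(2,3,p)$ triangle group $\Lambda_p$ of orientation preserving symmetries of the lifted triangulation.
\item An \emph{Abrikosov lattice} on such a triangulation is a solution of \eqref{GLE} whose lift to $\bH$ is $\Lambda_p$-invariant up to gauge, and whose zeros are simple and are exactly the vertices.
\end{itemize}

\begin{theorem}\label{thm:ground}
Let $g\ge2$, let $k>0$ be arbitrary, and suppose $X$ has a regular triangulation with $n$ vertices. There is $\kappa_0=\kappa_0(X,h,n)$ such that, for $\kappa\ge\kappa_0$, every ground state of degree $n$ is an Abrikosov lattice. Each regular triangulation of $X$ with $n$ vertices carries exactly one ground state up to gauge. All of these lift to the same solution on $\bH$, up to isometry and gauge.
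\end{theorem}

The second result compares different surfaces. It applies to all $X$ and $n$.

\begin{theorem}\label{thm:energy}
With the constants $\gamma_*$ and $u_0(m)$ defined below,
\begin{equation}\label{energy}
\lim_{\kappa\to\infty}\big(\min\cE_\kappa-2\pi n\log\kappa\big)\ \ge\ n\gamma_*+b^2|X|+2\pi n\,u_0(1).
\end{equation}
The right side depends only on $g$, $n$ and $|X|$. Equality holds if and only if $X$ has a regular triangulation with $n$ vertices.
\end{theorem}

To define the constants, let $U=f_0(r)e^{i\theta}$ be the radial degree one solution of $-\Delta U=(1-|U|^2)U$ on $\R^2$, and put
\[
\gamma_*=\lim_{R\to\infty}\Big(\int_{r<R}\big(|\n U|^2+\tfrac12(1-|U|^2)^2\big)-2\pi\log R\Big).
\]
Let $T=OMC$ be the geodesic triangle of curvature $-k^2$ with angles $\theta_0=\pi/p$, $\pi/2$, $\pi/3$ at $O$, $M$, $C$ and with area $|X|/(2pn)$. For $k>0$ the area condition follows from the Gauss--Bonnet formula. For $m\ge0$, with $r=\dist(\cdot,O)$, let $u$ and the number $u_0=u_0(m)$ be determined by
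\begin{equation}\label{model}
\Delta u=m^2u+b\ \text{ in }T,\qquad \partial_\nu u=0,\qquad \int_Tu=0,\qquad u=-\log r+u_0+o(1)\ \text{ at }O.
\end{equation}

By \cite{EEK}, surfaces with a regular triangulation exist whenever $p$ is an integer. This gives the following consequence.

\begin{corollary}
If $g\ge2$ and $n$ divides $12(g-1)$, the left side of \eqref{energy} attains its minimum on moduli space, precisely at the regularly triangulated surfaces. For large $\kappa$, the Klein quartic has a ground state of degree $24$, and the Bolza surface has one of degree $6$, vanishing exactly at the Weierstrass points.
\end{corollary}

In the flat case, optimality of the triangular lattice among lattices near the normal state is proved in \cite{TS}. Sandier and Serfaty \cite{SS} reduced the large $\kappa$ problem to a Coulomb energy and conjectured that the triangular lattice minimizes it among all configurations. Computer-assisted proofs have recently been given in \cite{O1,MS}. Universal optimality of the planar triangular lattice is proved by Fourier methods in \cite{O2}; see \cite{DS} for the lowest Landau level. In higher genus, solutions were constructed in \cite{CERS,ESZ,MM,Nagy}, and the limit $\kappa\to\infty$ was studied in \cite{Qing}. Regular triangulations are known to solve packing and covering problems \cite{Bav,FT}. We know of no earlier proof that they minimize a Coulomb, London or Ginzburg--Landau energy in negative curvature.

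We derive both theorems from a result on point configurations. For distinct points $x=(x_1,\dots,x_n)$ of $X$ and $m\ge0$, let
\begin{equation}\label{london}
-\Delta H+m^2H+b=2\pi\sum_i\delta_{x_i},\qquad\int_XH=0,
\end{equation}
and define
\[
W_m(x)=2\pi\sum_iH_i,\qquad H_i=\lim_{y\to x_i}\big(H(y)+\log\dist(y,x_i)\big).
\]
This is the renormalized London energy with penetration depth $1/m$. For $m=0$ it is the Coulomb energy.

\begin{theorem}\label{thm:key}
For every $X$, $n\ge1$, $m\ge0$ and $x$, we have $W_m(x)\ge2\pi n\,u_0(m)$. Equality holds if and only if $x$ is the vertex set of a regular triangulation. If equality holds and $g\ge2$, the Hessian of $W_m$ at $x$ is positive definite.
\end{theorem}

Thus the vertices of the tiling $\{3,p\}$ of $\bH$ minimize these energies among all cocompact periodic configurations of the same density. For $g=1$ and $m=0$ we recover the bound of \cite{O1,MS} on tori without a computer.

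The frame of the proof comes from \cite{O1,MS}. One transplants the lattice potential into the Voronoi cells of $x$ and uses it as a trial function in a dual problem. Areas, angles and edges are then counted in the manner of Fejes T\'oth \cite{FT}. In those papers the resulting local inequality is checked by interval arithmetic. Here there is a two-parameter family of potentials, so a structural argument is needed. We move pieces of $u$ rigidly, an idea taken from Dubinin's dissymmetrization \cite{Dub}. We then control the pieces added and removed by the Airy stress function of $u$, whose sign properties follow from the maximum principle.

Theorem \ref{thm:ground} has two limitations. We do not show that $\kappa_0$ is uniform in the genus, and the theorem does not cover fields near the upper critical field.

The paper is organized as follows. Section \ref{sec:dual} sets up the dual problem. Sections \ref{sec:lin} and \ref{sec:stress} study $u$ and its stress function, and Section \ref{sec:cost} contains the local inequalities. The theorems are proved in Sections \ref{sec:key} and \ref{sec:main}. Appendix \ref{app:ineq} contains an elementary estimate. Appendices \ref{app:limit} and \ref{app:unique} contain the analysis of \eqref{GLE} for large $\kappa$.

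\section{The dual problem}\label{sec:dual}

Put $F(t)=\frac12m^2t^2+bt$ and $L(V)=\frac12|\n V|^2+F(V)$. Let $X_\sigma$ be $X$ with the discs $D_\sigma(x_i)$ removed. A \emph{trial function} is a locally Lipschitz function $V$ on $X\setminus x$ such that $V+\log\dist(\cdot,x_i)$ is Lipschitz near each $x_i$, with value $u_0$ there. Set
\[
I(V)=\lim_{\sigma\to0}\Big(\int_{X_\sigma}L(V)+\pi n\log\sigma\Big).
\]

\begin{lemma}\label{lem:dual}
For every trial function, $W_m(x)-2\pi nu_0\ge2\big(\pi nu_0-I(V)\big)$.
\end{lemma}

\begin{proof}
Integration by parts gives $I(H)=\frac12W_m(x)$ and
\[
I(V)=I(H)+2\pi\sum_i(u_0-H_i)+\frac12\int_X\big(|\n(V-H)|^2+m^2(V-H)^2\big).
\]
Now drop the last integral.
\end{proof}

The same integration by parts on $T$ gives
\begin{equation}\label{IT}
\lim_{\sigma\to0}\Big(\int_{T\cap\{r>\sigma\}}L(u)+\frac{\theta_0}{2}\log\sigma\Big)=\frac{\theta_0u_0}{2}=\frac{\pi nu_0}{2pn}.
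\end{equation}

\section{The linear problem on the triangle}\label{sec:lin}

Write $\sn r=k^{-1}\sinh kr$, $\cs r=\cosh kr$, $\tn=\sn/\cs$ and $A(r)=\int_0^r\sn$, with $\sn r=r$ if $k=0$. Then $\cs=1+k^2A$. Hence a region $\{r\le t(\theta)\}$, in polar coordinates about any point, satisfies
\begin{equation}\label{GB}
\int\cs t\,d\theta=(\text{opening angle})+k^2(\text{area}).
\end{equation}
For a geodesic triangle, the right side is $\pi$ minus the sum of the other two angles.

Let $d_0=|OM|$, $s_0=|MC|$ and $R_0=|OC|$. A change of the unit of length rescales $k,m,b$ and shifts $W_m$ and $2\pi nu_0$ by the same amount. So until the end of Section \ref{sec:key}, and in Appendix \ref{app:ineq}, we assume $\tn d_0=1$. Then $k<1$.

In polar coordinates about $O$ we have $T=\{0\le\theta\le\theta_0,\ r\le t_0(\theta)\}$, with $M$ on the ray $\theta=0$. Let $\rho=\dist(\cdot,C)$. For a point $Y\in MC$ let $s=|MY|$ and $\omega=\pi/2-\angle OYM\in[0,\pi/6]$. Along $MC$,
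\begin{equation}\label{trig}
\tan\omega=\sn s,\qquad \sn t_0\,d\theta=\cos\omega\,ds,\qquad \cs t_0\,d\theta=d\omega.
\end{equation}

Away from $O$, the solution $u$ of \eqref{model} extends analytically across $\partial T$ by even reflection, also at $M$ and $C$. At $O$, separation of variables shows that $u+\log r$ is Lipschitz and $u_\theta=O(r^p)$. Moreover $\Delta u=F'(u)>0$. For $m>0$ this holds because $F'(u)$ is a positive multiple of the Neumann Green function of $-\Delta+m^2$.

\begin{proposition}\label{prop:mono}
If $y,z\in T\setminus\{O\}$ satisfy $r(y)\le r(z)$ and $\rho(y)\ge\rho(z)$, then $u(y)\ge u(z)$. Along $MC$, $u$ is strictly decreasing in $s$.
\end{proposition}

\begin{proof}
Suppose $u(z)-u(y)$ has a positive supremum over such pairs. By the expansion at $O$, it is attained at a pair with $y\ne O$. Since $(r,\rho)$ determines a point of $T$, at most one of the two constraints is an equality. If neither is, then $z$ is a local maximum of the extended $u$, which contradicts $\Delta u>0$.

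Suppose $r(y)=r(z)$. Then $\theta(y)<\theta(z)$, so $z\notin MC$. Let $\mathcal R$ be the rotation about $O$ taking $y$ to $z$. For $y'$ near $y$, possibly outside $T$, reflect $y'$ and $\mathcal Ry'$ back into $T$. Reflections in $OM$ and $OC$ preserve $r$. The reflection in $MC$ can be needed only for $y'$, and it decreases $r$. So the reflected pair satisfies the constraints. Hence $u\circ\mathcal R-u$ has a positive local maximum at $y$. This function is annihilated by $\Delta-m^2$, so it is constant near $y$, and by analyticity on the whole segment from $y$ to $O$. But it tends to $0$ at $O$.

If $\rho(y)=\rho(z)$, use the rotation about $C$ instead. Now $y\notin OM$. Reflections in $MC$ and $OC$ preserve $\rho$, and reflecting back across $OM$ decreases it. We get the same contradiction on the segment from $y$ to $C$.

Finally, if the analytic function $u$ were constant on $MC$, then $u_\theta$ would vanish on $\partial T$, hence in $T$. The Neumann condition on $MC$ would then make $u$ constant for $d_0<r<R_0$, contradicting $\Delta u>0$.
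\end{proof}

Let $\ell_1$ and $\ell_2$ be $\sn$ of the signed distances to the lines $MC$ and $OC$, positive in $T$. Call a direction at an interior point of $T$ \emph{forward} if the geodesic ray in that direction leaves $T$ through $MC\cup OC$, with $\rho$ non-increasing at the exit point. By convexity, $\rho$ is then non-increasing on the whole geodesic up to that point. The exit point lies between $C$ and the foot of the perpendicular to the side in question. Therefore
\begin{equation}\label{cone}
\text{forward directions lie in the convex cone spanned by }-\n\ell_1,\ -\n\ell_2 .
\end{equation}
Both $\n r$ and $-\n\rho$ are forward, so $\n r\cdot\n\rho\le0$. By Proposition \ref{prop:mono} and duality of cones, $-\n u$ is a non-negative combination of $\n r$ and $-\n\rho$. Hence $-\n u$ lies in the cone \eqref{cone}. Also $u_r\le0$, $u_\theta\le0$, and $u$ is non-decreasing on rays from $C$.

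\section{The stress function}\label{sec:stress}

Let $G=L(u)$. Define the constant $\alpha$ by $\int_{MC}(G-\alpha)\cs s\,ds=0$, and note that $\alpha\ge F(u(C))$. The tensor
\[
S=\big(F(u)-\tfrac12|\n u|^2-\alpha\big)h+du\otimes du
\]
satisfies $\operatorname{div}S=2F'(u)\,du=d\operatorname{tr}S$. In constant curvature this is the integrability condition for
\begin{equation}\label{airy}
\n^2\vp-k^2\vp\,h=S,\qquad \vp(C)=0,\quad\n\vp(C)=0,
\end{equation}
which therefore defines a function $\vp$ on $T\setminus\{O\}$. Along a unit speed geodesic with normal $\nu$,
\begin{equation}\label{geod}
\vp''-k^2\vp=G-\alpha-(\partial_\nu u)^2\le G-\alpha,
\end{equation}
with equality on the sides of $T$.

On each side the mixed component of $S$ vanishes, so $\partial_\nu\vp$ is constant there. Thus $\partial_\nu\vp=0$ on $MC$ and $OC$. Integrating \eqref{geod} against $\cs s$ along $MC$ gives $\n\vp(M)=0$, by the choice of $\alpha$. So $\partial_\nu\vp=0$ on $OM$ as well. Put
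\[
\Phi=-\vp(M),\qquad q=F(u(M))-\alpha-k^2\Phi,
\]
and write $\vp(s)$ for the restriction of $\vp$ to $MC$.

\begin{lemma}\label{lem:edge}
We have $q>0$ and $\Phi>0$. On $(0,s_0)$ the function $\vp'(s)/\sn(s_0-s)$ is positive and increasing, and
\begin{equation}\label{phi'}
\vp'(s)\le q\big(\sn s+\tfrac13\sn s_0\big).
\end{equation}
On $OM$ we have $G-\alpha\ge F(u)-\alpha\ge q+k^2\Phi$.
\end{lemma}

\begin{proof}
Use $\rho=s_0-s$ as the variable on $MC$. By Proposition \ref{prop:mono}, $u$ has a local minimum at $MC$ on each circle about $C$ of radius less than $s_0$. Hence $(\sn\rho\,u_\rho)_\rho\le F'(u)\sn\rho$ on $MC$. Since $F'(u)$ is non-decreasing in $\rho$ and $A=\sn^2/(1+\cs)$, integration gives $(1+\cs\rho)u_\rho\le F'(u)\sn\rho$. Therefore $Z(\rho)=F(u)\sn\rho-\int_0^\rho G\cs$ satisfies
\[
Z(0)=0,\qquad Z'=F'(u)u_\rho\sn\rho-\tfrac12u_\rho^2\cs\rho\ge\tfrac32u_\rho^2 .
\]
In particular $Z$ is strictly increasing. By \eqref{geod},
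\[
\vp_\rho\cs\rho-k^2\vp\sn\rho=(F(u)-\alpha)\sn\rho-Z .
\]
At $M$ this says $Z(s_0)=q\sn s_0$, so $q>0$. Using \eqref{geod} again,
\[
\Big(\frac{\vp_\rho}{\sn\rho}\Big)_\rho=\frac{u_\rho^2}{2\sn\rho}+\frac{Z}{\sn^2\rho}>0 .
\]
Since $\vp_\rho(M)=0$, this proves the positivity and monotonicity claims, and $\Phi>0$. Integrating from $\rho$ to $s_0$ gives
\[
-\vp_\rho\le Z(s_0)\Big(\frac13+\sn\rho\int_\rho^{s_0}\frac{1}{\sn^2}\Big)=Z(s_0)\Big(\frac13+\frac{\sn s}{\sn s_0}\Big),
\]
which is \eqref{phi'}. The last statement holds because $u\ge u(M)$ on $OM$.
\end{proof}

If $\ell$ is $\sn$ of the signed distance to a line, then $\n^2\ell=k^2\ell h$. So the function $\Pi_\ell=\n\vp\cdot\n\ell-k^2\vp\ell$ satisfies
\begin{equation}\label{Pi}
d\Pi_\ell=S(\n\ell,\cdot).
\end{equation}

\begin{lemma}\label{lem:hole}
On $\Omega=\{F(u)<\alpha\}$ we have $\vp\le0$, and $\vp$ is non-decreasing in all forward directions.
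\end{lemma}

\begin{proof}
By Lemma \ref{lem:edge}, $\Omega$ does not meet $OM$. Take a regular level curve of $u$ in $\Omega$, and orient it by turning $-\n u$ through $+\pi/2$. Since $-\n u$ lies in the cone \eqref{cone}, $\ell_1$ is non-decreasing and $\ell_2$ is non-increasing along the curve. So the curve is not closed, and it runs from $MC$ to $OC$.

Along the curve, \eqref{Pi} reads $d\Pi_\ell=(F(u)-\frac12|\n u|^2-\alpha)\,d\ell$, and the coefficient is negative. We have $\Pi_{\ell_1}=0$ on $MC$ and $\Pi_{\ell_2}=0$ on $OC$. Hence $\Pi_{\ell_1}\le0$ and $\Pi_{\ell_2}\le0$ on the curve, and by continuity on all of $\Omega$.

The set $\Omega$ is star-shaped about $C$. Given a ray from $C$ into $T$, let $\ell$ belong to the line through $C$ perpendicular to it, with $\ell>0$ on the ray. The angle at $C$ is acute, so $\ell$ is a non-negative combination of $\ell_1$ and $\ell_2$. On the ray we get $\cs^2\!\rho\,(\vp/\cs\rho)_\rho=\Pi_\ell\le0$, so $\vp\le0$. Then $\n\vp\cdot\n\ell_j\le k^2\vp\ell_j\le0$ for $j=1,2$, and \eqref{cone} finishes the proof.
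\end{proof}

\section{Cost estimates}\label{sec:cost}

Let $\beta=\lim_{\sigma\to0}\big(\int_\sigma^{R_0}(G(r,\theta_0)-\alpha)\sn r\,dr+\frac12\log\sigma\big)$. The \emph{cost} of a function $V$ on a triangle $D$ with apex $O$ and apex angle $\lambda$ is
\[
\lim_{\sigma\to0}\Big(\int_{D\cap\{r>\sigma\}}(L(V)-\alpha)+\frac\lambda2\log\sigma\Big)-\beta\lambda .
\]
Let $\gamma$ be the cost of $u$ on $T$. The radial function
\begin{equation}\label{radial}
V=u(\min(r,R_0),\theta_0)
\end{equation}
has cost at most $0$ on any triangle whose base lies in $\{r\ge R_0\}$, because $F(u(C))\le\alpha$.

The cost of $u$ per unit angle, on the ray $\theta$ cut off at length $t$, is
\[
K(t,\theta)=\lim_{\sigma\to0}\Big(\int_\sigma^t(G-\alpha)\sn r\,dr+\tfrac12\log\sigma\Big)-\beta .
\]
We compare it with $c=\vp_r\sn r-\vp\cs r$. By \eqref{airy},
\[
c_r=(G-\alpha)\sn r-\frac{u_\theta^2}{\sn r},\qquad c_\theta=u_ru_\theta\sn r\ge0 .
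\]
Since $c(C)=0$ and $c_\theta\to0$ at $O$, it follows that $K\ge c$, with equality on $OM$. Along $MC$, \eqref{trig} gives
\begin{equation}\label{cMC}
c\,d\theta=\vp'(s)\sin\omega\cos\omega\,ds-\vp(s)\,d\omega .
\end{equation}
So $c>0$ on $MC\setminus\{C\}$, and $\gamma=\int_0^{\theta_0}K(t_0(\theta),\theta)\,d\theta>0$.

\subsection{Bases at distance at most $d_0$}

Extend $u$ to $\{\theta\le0,\ r\le d_0\}$ by $u(r,\theta)=u(r,0)$, and extend $G$ and $K$ in the same way. We still have $G=L(u)$.

Let $Q\in T\setminus\{O\}$ and $\theta(Q)\le\lambda<\pi/2$, and put $\tau=\lambda-\theta(Q)$. Let $N$ be the foot of the perpendicular from $Q$ to the ray $\theta=-\tau$. The segment $NQ$ crosses the line $OM$ at a point $P$. Since $r$ increases along $NQ$, the point $Q$ lies on or beyond the perpendicular to $OM$ at $P$. Hence $P$ lies between $O$ and $M$, and $PQ\subset T$.

The direction of $PQ$ is forward. Indeed, an exit through $MC$ is at an acute angle of a right triangle, and on $OC$ we have $\n\rho=-\n r$. In particular $u$ is non-increasing along $NQ$. Segments in $\partial T$ are included below by continuity.

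We write $w(Q,\lambda)$ for the cost of $u$ on the right triangle $ONQ$.

\begin{lemma}\label{lem:seg}
With $\sigma$ the arc length from $N$, we have $\int_{NQ}(G-\alpha)\cs\sigma\,d\sigma\ge0$.
\end{lemma}

\begin{proof}
If $Q\notin\Omega$, then $G\ge F(u)\ge\alpha$ on the whole segment. Suppose $Q\in\Omega$. Let $\ell$ belong to the line $ON$, so that $\ell=\sn\sigma$ and $\Pi_\ell=\vp'\cs\sigma-k^2\vp\sn\sigma$ on $PQ$. By \eqref{geod}, the integral over $PQ$ is at least $\Pi_\ell(Q)-\Pi_\ell(P)$. By Lemma \ref{lem:hole}, $\Pi_\ell(Q)\ge0$.

From $P$ to $M$ we have $d\Pi_\ell=(G-\alpha)\,d\ell\ge k^2\Phi\,d\ell$, and $\Pi_\ell(M)=k^2\Phi\,\ell(M)$. Hence $\Pi_\ell(P)\le k^2\Phi\,\ell(P)$. By Lemma \ref{lem:edge}, the integral over $NP$ is at least $k^2\Phi\,\ell(P)$.
\end{proof}

\begin{proposition}\label{prop:short}
We have $w(Q,\lambda)\le\gamma$. Equality requires $\theta(Q)=\lambda=\theta_0$.
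\end{proposition}

\begin{proof}
Move $Q$ outward on its ray, keeping $\lambda$ fixed. The derivative of $w$ with respect to $|ON|$ is the integral in Lemma \ref{lem:seg}. So we may assume $Q\in MC$, with parameters $s_*,\theta_*,\omega_*$. If $\tau=0$, the claim follows from $K>0$ on $MC\setminus\{C\}$.

Let $\tau>0$, and describe $NP$ by $r=t(\theta)$. Then
\begin{equation}\label{split}
w=\gamma-\int_{\theta_*}^{\theta_0}K(t_0,\theta)\,d\theta-\int_{QPM}(G-\alpha)+\int_{-\tau}^0K(t,0)\,d\theta .
\end{equation}
Put $\chi=\pi/2-\angle OPN$ and $\ve=\angle PQM$. The angles $\angle OPN$ and $\angle QPM$ are vertical, so $0<\ve\le\chi$. If $Q=M$, put $\ve=\chi$. We estimate the three integrals in turn.

By \eqref{cMC} and an integration by parts, the first is at least
\[
\int_{s_*}^{s_0}\vp'(s)\,y(s)\,ds,\qquad y:=\omega-\omega_*+\sin\omega\cos\omega .
\]

For the second, use polar coordinates about $Q$, with radius $\tilde r$, and put $\tilde c=\vp_{\tilde r}\sn\tilde r-\vp\cs\tilde r$. By \eqref{geod}, the ray ending at $Y\in PM$ contributes at least $\vp(Q)+\tilde c(Y)$ per unit angle. As $Y$ moves from $M$ to $P$,
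\[
d\tilde c=(G-\alpha)\,dA(\tilde r)\ge\Phi\,d(\cs\tilde r),\qquad \tilde c(M)=\Phi\cs s_* .
\]
So $\tilde c\ge\Phi\cs\tilde r$ on $PM$. By \eqref{GB}, the second integral is at least $\ve\vp(Q)+\Phi\chi$. This also holds when $Q=M$.

For the third, $K(d_0,0)=\Phi\cs d_0$ and Lemma \ref{lem:edge} give
\[
K(t,0)\le\Phi\cs t-q\big(A(d_0)-A(t)\big).
\]
By \eqref{GB}, the third integral is at most $\Phi\chi-qD$, where $D=\int_{-\tau}^0(A(d_0)-A(t))\,d\theta$.

The terms $\Phi\chi$ cancel in \eqref{split}. Since $-\vp(Q)=\int_{s_*}^{s_0}\vp'$, we obtain
\begin{equation}\label{wbound}
w\le\gamma+J-qD,\qquad J:=\int_{s_*}^{s_0}\vp'(s)\big(\ve-y(s)\big)\,ds .
\end{equation}
To bound $D$, use the variable $\chi'=\int_{-\tau}^\theta\cs t\,d\theta\in[0,\chi]$. By the law of sines, $\sn t\cos\chi'$ is constant on $NP$, so $\sn t\le\sn d_0\cos\chi/\cos\chi'$. As $\tn d_0=1$,
\[
\frac{A(d_0)-A(t)}{\cs t}=\frac{\sn^2d_0-\sn^2t}{(\cs d_0+\cs t)\cs t}\ge\frac12\Big(1-\frac{\cos^2\chi}{\cos^2\chi'}\Big).
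\]
Hence $D\ge\frac12(\chi-\sin\chi\cos\chi)\ge\frac12(\ve-\sin\ve\cos\ve)$. Lemma \ref{lem:num} of Appendix \ref{app:ineq} now gives $J<qD$.
\end{proof}

The next lemma will handle obtuse Delaunay triangles.

\begin{lemma}\label{lem:obtuse}
Let $\theta(Q)\le\lambda\le\lambda'<\pi/2$. Then $w(Q,\lambda)\ge0$ or $w(Q,\lambda')\le w(Q,\lambda)$.
\end{lemma}

\begin{proof}
The function $K(t,0)=c(t,0)$ increases with $t$. Let $d=|ON|$ for the angle $\lambda$.

Suppose $K(d,0)\ge0$. Then $c\ge0$ on $(OM\cup MC)\cap\{r\ge d\}$. Since $c_\theta\ge0$, we get $K\ge0$ wherever $r\ge d$, and so $w(Q,\lambda)\ge0$.

Suppose $K(d,0)<0$. As the angle at $O$ increases, $|ON|$ decreases, and so does $\eta=\angle OQN$. With $l=|NQ|$,
\[
\partial_\lambda w=K(|ON|,0)-|\partial_\lambda\eta|\int_0^l(G-\alpha)\sn(l-\sigma)\,d\sigma .
\]
The first term stays negative. The weight $\sn(l-\sigma)/\cs\sigma$ is non-negative and decreasing, and Lemma \ref{lem:seg} applies to each initial part of $NQ$ (trivially to parts of $NP$). So the integral is non-negative.
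\end{proof}

\subsection{Bases at distance greater than $d_0$}

For $d_0\le R\le R_0$ let $\vartheta(R)$ be the polar angle of the point of $MC$ at distance $R$ from $O$. Put $\vartheta=0$ for $R\le d_0$ and $\vartheta=\theta_0$ for $R\ge R_0$.

\begin{proposition}\label{prop:long}
Let $OC_1C_2$ be a triangle with $R_j=|OC_j|\le R_0$, whose base line has distance $d>d_0$ from $O$. There is a function $V$ on it, of cost less than $2\gamma$, such that $V=u(r,\vartheta(R_j))$ on $OC_j$ and $V+\log r$ is Lipschitz.
\end{proposition}

\begin{proof}
Let $\theta_j=\vartheta(R_j)=\arccos(\tn d_0/\tn R_j)$ and $\lambda_j=\arccos(\tn d/\tn R_j)<\theta_j$. The apex angle $\lambda$ equals $\lambda_1+\lambda_2$ or $|\lambda_1-\lambda_2|$. The derivatives of $\lambda_j$ and $\theta_j$ with respect to $\log\tn R_j$ are $\cot\lambda_j>\cot\theta_j$. It follows that $|\theta_1-\theta_2|<\lambda<\theta_1+\theta_2$. Thus
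\[
\theta_*:=\tfrac12(\theta_1+\theta_2-\lambda)\in\big(0,\min(\theta_1,\theta_2)\big).
\]
Let $s_j$, and $s_*,\omega_*$, be the parameters of the points of $MC$ with polar angles $\theta_j$ and $\theta_*$.

On the side $OC_j$ place an isometric copy of $T\cap\{\theta_*\le\theta\le\theta_j\}$, carrying $u$. The two copies meet along a segment $OP$, where the functions agree. Their union has angle $\pi+2\omega_*$ at $P$. What remains is the triangle $C_1PC_2$, with obtuse angle $\pi-2\omega_*$ at $P$ and with $|C_jP|=s_j-s_*$.

For $z$ in this triangle let $V(z)$ be the value of $u$ on $MC$ at
\[
s(z)=\max_{j=1,2}\big(s_j-|zC_j|\big).
\]
This matches the values on $C_jP$. The altitude from $P$ cuts $C_1PC_2$ into right triangles with hypotenuses $C_jP$, so $s(z)\ge s_*$.

The set on which the maximum is attained by the index $j$ is star-shaped about $C_j$. A ray of length $l$ in it contributes, per unit angle and with $s=s_j-l$,
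\[
\vp(s_j)-\vp(s)\cs l-\vp'(s)\sn l\ \le\ |\vp(s_*)|\cs l .
\]
Here we used \eqref{geod} on $MC$ and Lemma \ref{lem:edge}. Summing with \eqref{GB}, the triangle $C_1PC_2$ contributes at most $2\omega_*|\vp(s_*)|$. On the other hand, \eqref{cMC} gives $\int_0^{\theta_*}K(t_0,\theta)\,d\theta>\omega_*|\vp(s_*)|$. So each of the two copies costs less than $\gamma-\omega_*|\vp(s_*)|$.
\end{proof}

\section{Proof of Theorem \ref{thm:key}}\label{sec:key}

\paragraph{The Voronoi graph.}
Lift $x$ to the universal cover and form the Voronoi tessellation. Its edges project to a graph on $X$ with $n$ faces, all discs, and with all valences at least $3$. By Euler's formula the graph has at most $3(n+2g-2)=pn/2$ edges, with equality only if it is trivalent.

Each edge $e$ is the base of two mirror image triangles whose apices are the adjacent sites. These triangles tile $X$. Let $d(e)$ be the distance from the sites to the line of $e$. Let $t$ be the distance to the sites along that line, and let $R_v$ be the value of $t$ at a vertex $v$.

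Say that $e$ \emph{rises} at its end $v$ if $t$ increases along $e$ starting from $v$. The sites nearest to $v$ lie on a circle about $v$. The edges at $v$ correspond to the arcs between consecutive sites, of angles $2\eta_e$ with $\sum\eta_e=\pi$. We have $\sn d(e)=\sn R_v\sin\eta_e$, and $e$ rises at $v$ exactly when $\eta_e\ge\pi/2$. Hence at most one edge rises at $v$, and it has the largest $d(e)$ among the edges at $v$.

Call $e$ \emph{short} if $d(e)\le d_0$ and $t<R_0$ somewhere on $e$, and \emph{long} otherwise. Call $v$ \emph{exceptional} if a short edge rises at $v$. All edges at an exceptional vertex are short.

\paragraph{The trial function.}
To each vertex $v$ we assign a point $Q_v=(\min(R_v,R_0),\theta_v)\in T$. On each segment from $v$ to a nearest site, $V$ will equal $u(\min(r,R_0),\theta_v)$. For a short edge $e$ at $v$ put
\[
\lambda(v,e)=\arccos\frac{\tn d(e)}{\tn\min(R_v,R_0)} .
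\]
We will have
\begin{equation}\label{adm}
\theta_v\le\lambda(v,e)\quad\text{for every short edge $e$ at $v$.}
\end{equation}
If $v$ is not exceptional, take $\theta_v=\vartheta(R_v)$. Then \eqref{adm} follows from $d(e)\le d_0$.

Over all parts of edges where $t\ge R_0$ we use \eqref{radial}. Over the rest of a long edge we use Proposition \ref{prop:long}; the ends of such an edge are not exceptional.

Now let $e$ be short and not rising at its end $v$. Consider the right triangle formed by a site, its foot on the line of $e$, and the point of that line on the side of $v$ where $t=\min(R_v,R_0)$. It is congruent to the triangle $ONQ_v$ with angle $\lambda(v,e)$, and we transplant the extended $u$ by this congruence.

If $e$ rises at neither end, the foot lies in $e$. The two transplants both equal $u(r,0)$ on their common side, and together they define $V$ over $e$.

If $e$ rises at its other end $v'$, we use the transplant from $v$ over $e$ only. It places $v'$ at some polar angle $\theta$, and we define $\theta_{v'}=\max(\theta,0)$. Then $Q_{v'}\in T$, and \eqref{adm} holds for $(v',e)$. It holds for the other edges at $v'$ because their $d$ is smaller. Since $R_{v'}<R_v$, this rule defines $\theta_{v'}$ at all exceptional vertices, in order of decreasing $R_{v'}$.

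The resulting $V$ is continuous across the segments from sites to vertices by construction, and across Voronoi edges by mirror symmetry. It is therefore a trial function.

\paragraph{The inequality.}
Let $\cost(e)$ be the cost of $V$ on one of the two triangles over $e$. The areas of all the triangles add up to $2pn|T|$, and their apex angles to $2pn\theta_0$. So \eqref{IT} and Lemma \ref{lem:dual} give
\begin{equation}\label{total}
W_m(x)-2\pi nu_0\ge4\Big(pn\gamma-\sum_e\cost(e)\Big).
\end{equation}
A long edge has $\cost(e)<2\gamma$. For a short edge, $\cost(e)$ is at most the sum over its two ends of $\pm w(Q_v,\lambda(v,e))$, with the minus sign exactly at a rising end.

Group these terms by vertices. At a non-exceptional vertex each term is at most $\gamma$, by Proposition \ref{prop:short}. At an exceptional vertex, apply Lemma \ref{lem:obtuse} to the rising edge and one other edge. Together with Proposition \ref{prop:short}, it shows that these two terms have sum at most $\gamma<2\gamma$. Consequently
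\[
\sum_e\cost(e)\le2\gamma\cdot\#\{\text{edges}\}\le pn\gamma ,
\]
which proves the bound.

\paragraph{Equality.}
If equality holds, the graph is trivalent and has no long edges and no exceptional vertices. By Proposition \ref{prop:short}, $Q_v=C$ and $\lambda(v,e)=\theta_0$ throughout, so $d(e)=d_0$ for all $e$. The Delaunay triangles are then equilateral with side $2d_0$. Conversely, the medians cut a regular triangulation into $2pn$ copies of $T$. Even reflection of $u$ then solves \eqref{london}, so $H_i=u_0$ for all $i$.

\paragraph{The Hessian.}
Let $g\ge2$, let $x$ be regular, and move it with a non-zero velocity for a small time $\delta>0$. The Voronoi graph keeps its combinatorial type and has no exceptional vertices.

The derivatives $\dot d(e)$ do not all vanish. Otherwise the velocities would agree with a Killing field on each Delaunay triangle. These fields would coincide for adjacent triangles and give a non-zero Killing field on $X$, which is impossible. The total area of the triangles is fixed, so $\sum_e\dot d(e)=0$. Hence $\dot d(e)<0$ for some $e$.

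Apply \eqref{wbound} at an end of this edge. Both $\tau$ and $d_0-|OP|$ are of exact order $\delta$. As $\ve$ is small, $J\le0$ by Lemma \ref{lem:num}. Therefore
\[
\gamma-w\ge q\tau\big(A(d_0)-A(|OP|)\big)\ge c_1\delta^2,\qquad c_1>0 .
\]
By \eqref{total}, $W_m$ grows at least quadratically in every direction. \qed

\section{Proof of Theorems \ref{thm:ground} and \ref{thm:energy}}\label{sec:main}

We return to the original unit of length and write $W=W_1$. A sequence of solutions of \eqref{GLE} with $\kappa\to\infty$ is \emph{almost minimizing} if $\cE_\kappa=\min\cE_\kappa+o(1)$ along it. The next two statements are proved in Appendices \ref{app:limit} and \ref{app:unique}.

\begin{proposition}\label{prop:limit}
We have $\min\cE_\kappa=2\pi n\log\kappa+n\gamma_*+b^2|X|+\min W+o(1)$. For large $\kappa$, the terms of an almost minimizing sequence have exactly $n$ zeros, all simple. Along a subsequence the zeros converge to a minimizer of $W$.
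\end{proposition}

\begin{proposition}\label{prop:unique}
If the zeros of two almost minimizing sequences converge to the same nondegenerate minimizer of $W$, then the two solutions are gauge equivalent for large $\kappa$.
\end{proposition}

Theorem \ref{thm:energy} follows from Proposition \ref{prop:limit} and Theorem \ref{thm:key}.

To prove Theorem \ref{thm:ground}, take any sequence of ground states with $\kappa\to\infty$. By the same two results, the zeros of a subsequence converge to the vertices of a regular triangulation. Write $X=\Gamma\backslash\bH$ accordingly, and choose a finite index normal subgroup $\Gamma'$ of $\Lambda_p$ contained in $\Gamma$.

The right side of \eqref{energy} is multiplied by the degree under a covering. So the lifts of our solutions to $X'=\Gamma'\backslash\bH$ are almost minimizing, and so are their pullbacks by the finite group $\Lambda_p/\Gamma'$. The zeros of all these sequences converge to the same configuration, which is nondegenerate by Theorem \ref{thm:key}. By Proposition \ref{prop:unique}, the lift is $\Lambda_p$-invariant up to gauge for large $\kappa$. The unique zero near a vertex is then fixed by the rotation about that vertex, so it is the vertex. Since the sequence was arbitrary, all ground states are Abrikosov lattices for large $\kappa$.

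A solution and its bundle are determined up to isomorphism by
\[
f=|\psi|,\qquad v=\im(\n_a\psi/\psi).
\]
Hence a $\Lambda_p$-invariant solution descends to every quotient of $\bH$ by a torsion-free subgroup of finite index, with the same energy and flux per unit area. This puts a ground state on each regular triangulation of $X$ with $n$ vertices. It also lets us transfer any two ground states to the same triangulation of $X'$, where they are gauge equivalent by Proposition \ref{prop:unique}. \qed

\appendix

\section{An elementary inequality}\label{app:ineq}

\begin{lemma}\label{lem:num}
The quantity $J$ in \eqref{wbound} satisfies $J\le0$ for $\ve\le0.3$. For all $\ve\in(0,\pi/2]$ it satisfies $J<\frac q2(\ve-\sin\ve\cos\ve)$.
\end{lemma}

\begin{proof}
Put $z=\sn s=\tan\omega$ and $z_*=\sn s_*$. We have $\sn s_0=1/\sqrt3$ and $k<1$, so $\rho\le\sn\rho\le1.052\rho$ on $[0,s_0]$.

Let $\ve\le0.3$. The derivative $\omega'(s)=(1+k^2z^2)^{1/2}/(1+z^2)$ decreases, and so does $dy/d\omega=2\cos^2\omega$. Thus $y$ is increasing and concave in $s$. Its end values satisfy $y(s_*)\ge0.8\,\omega_*$ and $y(s_0)\ge0.956-\omega_*$.

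Take means over $[s_*,s_0]$ with the weight $\sn(s_0-s)$. The mean $\mu$ of $(s-s_*)/(s_0-s_*)$ is within a factor $1.052$ of $1/3$, so $0.316\le\mu\le0.351$. The mean of $y$ is therefore at least
\[
0.8(1-\mu)\omega_*+\mu(0.956-\omega_*)>0.3 .
\]
Now $\vp'/\sn(s_0-s)$ is positive and increasing, while $\ve-y$ is decreasing with negative mean. Chebyshev's inequality gives $J\le0$.

Let $\ve\ge0.3$. Since $1+z^2\le4/3$, we have $y\ge\frac34(z-z_*)+\frac34z$. So
\[
\ve-y\le e-\tfrac32(z-z_*),\qquad e:=\ve-\tfrac34z_* ,
\]
and we may assume $e>0$. By \eqref{phi'} and $ds\le dz$,
\begin{align*}
\frac Jq&\le\int_0^{2e/3}\Big(z_*+\frac1{3\sqrt3}+\zeta\Big)\Big(e-\frac32\zeta\Big)d\zeta\\
&=\frac{e^2}{9\sqrt3}+\frac49\ve e^2-\frac{10}{27}e^3\ \le\ 0.065\,\ve^2+0.1\,\ve^3 .
\end{align*}
Here the sum of the last two terms is largest at $e=0.8\ve$. On the other hand $\frac12(\ve-\sin\ve\cos\ve)\ge\ve^3/3-\ve^5/15$. The convex function $0.065/\ve+0.1+\ve^2/15$ is less than $0.33$ at $\ve=0.3$ and at $\ve=\pi/2$, which completes the proof.
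\end{proof}

\section{The limit $\kappa\to\infty$}\label{app:limit}

Proposition \ref{prop:limit} is of a standard type; compare \cite{Qing}. We include a proof because it is needed for almost minimizing sequences. We use two known results, with $e_\kappa(w)=|\n w|^2+\frac{\kappa^2}2(1-|w|^2)^2$.

\begin{enumerate}
\item[(a)] (\cite{JS,AP}) Suppose $\int e_\kappa(w_\kappa)=O(\log\kappa)$ on a planar disc. Along a subsequence, the Jacobians of $w_\kappa$ converge in $(C_c^{0,\nu})^*$, for all $\nu>0$, to a finite sum $\pi\sum d_i\delta_{y_i}$ with non-zero integers $d_i$. Moreover
\[
\liminf_{\kappa\to\infty}\Big(\int_{D_\sigma(y_i)}e_\kappa(w_\kappa)-2\pi|d_i|\log(\kappa\sigma)\Big)
\]
is bounded below uniformly for small $\sigma$. If $|d_i|=1$, it is at least $\gamma_*-o(1)$ as $\sigma\to0$.
\item[(b)] (\cite{BMR,Mir}) An entire solution of $-\Delta w=(1-|w|^2)w$ with $\int(1-|w|^2)^2<\infty$ has $\int(1-|w|^2)^2=2\pi d^2$ for an integer $d$. If $|d|=1$, then $w$ is $U$ or $\bar U$, up to a translation and a constant phase.
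\end{enumerate}

\paragraph{Upper bound.}
For a configuration $x$, let $B_x=H+b$ with $m=1$, and let $v_x=-*dB_x$. Then $(1-\Delta)B_x=2\pi\sum\delta_{x_i}$, and
\begin{equation}\label{outer}
\int_{X_\sigma}|v_x|^2+B_x^2=2\pi n\log\frac1\sigma+W(x)+b^2|X|+o(1).
\end{equation}
Take $v=v_x$, with $f=f_0(\kappa r)/f_0(\kappa\sigma)$ in the discs $D_\sigma(x_i)$ and $f=1$ elsewhere. Letting $\kappa\to\infty$ and then $\sigma\to0$ gives the upper bound on $\min\cE_\kappa$.

\paragraph{Lower bound.}
Consider an almost minimizing sequence. Put $B=*da$ and $j=f^2v$. By \eqref{GLE}, $f\le1$ and $j=-*dB$. In isothermal discs choose Coulomb gauges with $\|a\|_{H^1}^2=O(\log\kappa)$, so that (a) applies to $\psi$.

The form $da+dj$ is twice the Jacobian of $\psi$ plus $d((1-f^2)a)$, and $(1-f^2)a\to0$ in $L^2$. Hence, along a subsequence, $(1-\Delta)B\to2\pi\sum d_i\delta_{x_i}$ in $W^{-1,s}$ for $s<2$, with $\sum d_i=n$. So $B$ converges in $W^{1,s}$, $j$ converges in $L^s$, and $a$ is bounded in $C^{0,\nu}$ for $\nu<1$. It follows that the energies with and without $a$ in $D_\sigma(x_i)$ differ by $O(\sigma)$ in the limit. The conformal factor also contributes $O(\sigma)$.

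By (a) and the upper bound, $\sum|d_i|\le n$, so all $d_i>0$. The energy in $X_\sigma$ is then at most $2\pi n\log(1/\sigma)+O(1)$. By lower semicontinuity it is at least $2\pi\sum d_i^2\log(1/\sigma)-O(1)$, so all $d_i=1$. Now (a) and \eqref{outer} give, for each fixed $t\in(0,1]$,
\begin{equation}\label{lower}
\cE_{t\kappa}(\psi,a)\ge2\pi n\log(t\kappa)+n\gamma_*+b^2|X|+W(x)-o(1).
\end{equation}
The case $t=1$ proves the expansion and shows that $x$ minimizes $W$. It also leaves no room for a loss in lower semicontinuity, so
\begin{equation}\label{strong}
\big(df,\ \kappa(1-f^2),\ fv,\ B\big)\to(0,0,v_x,B_x)\quad\text{in }L^2(X_\sigma)\text{ for all }\sigma>0 .
\end{equation}
Subtracting \eqref{lower} from the upper bound and letting $t\to1$ gives
\begin{equation}\label{pot}
\limsup\,\kappa^2\!\int_X(1-f^2)^2\le2\pi n .
\end{equation}

\paragraph{The cores.}
Rescale by $\kappa$ about any sequence of points. By elliptic estimates, a subsequence of $\psi$ converges in $C^1_{\rm loc}$ to a solution as in (b). There are points tending to each $x_i$ at which $f\le1/2$, since otherwise $da+dj=d((f^2-1)v)\to0$ near $x_i$. This produces $n$ non-constant limits. By (b) and \eqref{pot}, each has $|d|=1$, and all other limits are constants of modulus one.

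So there are exactly $n$ zeros, all simple, and all of index $+1$ because the degree is $n$. About each zero the limit is $U$ up to a phase. For a sufficiently large fixed $L$ and all large $\kappa$,
\begin{equation}\label{outside}
f\ge0.9,\quad|v|\le\kappa/10\qquad\text{outside the discs of radius $L/\kappa$ about the zeros.}
\end{equation}
We call these discs the \emph{cores}. This proves Proposition \ref{prop:limit}. \qed

\section{Local uniqueness}\label{app:unique}

We prove Proposition \ref{prop:unique}. Uniqueness near nondegenerate critical points of a renormalized energy goes back, for planar domains, to Pacard and Rivi\`ere \cite{PR}. Our argument uses the following theorem of del Pino, Felmer and Kowalczyk \cite{DFK}.

\begin{enumerate}
\item[(c)] Let $\Psi:\R^2\to\mathbb C$ satisfy $\int|\n\Psi|^2-(1-|U|^2)|\Psi|^2+2(\re\bar U\Psi)^2=0$, with each of the three terms integrable. Then $\Psi$ is a real linear combination of $\partial_1U$ and $\partial_2U$.
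\end{enumerate}

\paragraph{Aligning the zeros.}
Let $x$ be the common limit of the zeros. To $\zeta\in\bigoplus T_{x_i}X$ associate linearly a vector field $Y_\zeta$ on $X$ which is Killing on a fixed disc about each $x_i$ and has value $\zeta_i$ at $x_i$. Choose $\zeta=\zeta_\kappa\to0$ so that the time one flow of $Y_\zeta$ takes the zeros of the first solution to those of the second. Put $\delta=|\zeta|$.

Pull the second solution back by this flow. We then have solutions $(f_1,v_1,a_1)$ and $(f_2,v_2,a_2)$ with the same zeros, for metrics $h$ and $h_2=h+O(\delta)$. The two metrics agree outside a fixed set $X_\sigma$. Let $\xi=f_2-f_1$ and $\eta=v_2-v_1$. The winding numbers agree, so $d\eta=da_1-da_2$ on all of $X$. Set
\[
\cQ=\int_X|d\xi|^2+\kappa^2\xi^2+|d\eta|^2+\frac12\sum_{j=1,2}\big(|v_j|^2\xi^2+f_j^2|\eta|^2\big).
\]

\paragraph{The estimate $\cQ=O(\delta^2)$.}
In these variables \eqref{GLE} reads
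\[
-\Delta f+f|v|^2=\kappa^2f(1-f^2),\qquad d^*da=f^2v .
\]
Subtract the equations for the two solutions, and test with $\xi$ and $\eta$. No boundary terms arise at the zeros, because there $\xi=O(r)$, $\eta=O(1/r)$, and the circulation of $\eta$ tends to $0$. We obtain
\[
\cQ+\int_X\Big(\kappa^2(f_1^2+f_1f_2+f_2^2-2)\xi^2+(f_1+f_2)\,\xi\,(v_1+v_2)\cdot\eta\Big)=O(\delta\sqrt\cQ).
\]
The right side comes from $h_2-h$, and is estimated by \eqref{strong} and \eqref{outside}.

Outside the cores, \eqref{outside} shows that the integrand here is at least $-\frac15$ times that of $\cQ$. In the cores, $f_j$ is comparable to $\kappa r$ and $|v_j|=O(1/r)$. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{Qcore}
\cQ\lesssim\kappa^2\int_{\rm cores}\xi^2+\delta\sqrt\cQ .
\end{equation}

We claim that the first term on the right is $o(\cQ)$. If $\cQ>0$, divide $(\xi,\eta)$ by $\sqrt\cQ$ and rescale by $\kappa$ about a zero. Along a subsequence we get a weak limit $(\xi_\infty,\eta_\infty)$ on $\R^2\setminus\{0\}$, with $\xi_\infty\in H^1$ and with $\xi_\infty/r$ and $f_0\eta_\infty$ in $L^2$. The rescaled $d\eta$ tends to $0$ in $L^2$, so $\eta_\infty=d\chi$ for a single-valued function $\chi$. The limiting equations are
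\[
-\Delta\xi_\infty+\big(r^{-2}+3f_0^2-1\big)\xi_\infty+2f_0\,d\theta\cdot d\chi=0,\qquad d^*\big(f_0^2\,d\chi+2f_0\xi_\infty\,d\theta\big)=0 .
\]
They say that $\Psi=(\xi_\infty+if_0\chi)e^{i\theta}$ solves the equation linearized at $U$.

By the second equation, the circular mean $\bar\chi$ has $rf_0^2\bar\chi'$ constant. The constant is zero because $f_0\,d\chi\in L^2$, so we may take $\bar\chi=0$. Then $\n\Psi$ and $\Psi/r$ are in $L^2$, since $f_0'\lesssim f_0/r$. Testing the linearized equation with cut-offs of $\Psi$, and using $1-f_0^2\lesssim r^{-2}$, we get the hypothesis of (c). No non-zero combination of $\partial_1U$ and $\partial_2U$ vanishes at the origin, so $\Psi/r\in L^2$ forces $\Psi=0$.

The claim follows by Rellich's theorem, and \eqref{Qcore} gives $\cQ=O(\delta^2)$. In particular the solutions are gauge equivalent if $\delta=0$.

\paragraph{Proof that $\delta=0$.}
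Suppose $\delta>0$ along a subsequence, and $\zeta/\delta\to\hat\zeta$. Let $Y=Y_{\hat\zeta}$ have flow $\phi_t$, and put $h_t=\phi_t^*h$. Let $v_t$ and $\mathcal F_t$ be the pullbacks by $\phi_t$ of $v_{\phi_tx}$ and $*B_{\phi_tx}$. Then $v_t-v_0$ is smooth, $\mathcal F_t=\mathcal F_0-d(v_t-v_0)$, and $d^*\mathcal F_t=v_t$ in the metric $h_t$.

This is a coercive linear problem for $v_t-v_0$ in the space $\mathcal H$ of $L^2$ one-forms with $L^2$ differential, and it depends smoothly on $t$. It is the Euler--Lagrange equation of the energy in \eqref{outer}. Therefore
\begin{equation}\label{force}
\frac d{dt}W(\phi_tx)=\int_X\partial_h\big[(|v_t|^2+|\mathcal F_t|^2)\,d{\rm vol}\big]_{h=h_t}(\mathcal L_Yh_t).
\end{equation}
The integrand is supported in $X_\sigma$.

Since $\cQ=O(\delta^2)$, a subsequence of $(\eta,d\eta)/\delta$ converges weakly in $L^2_{\rm loc}(X\setminus x)$ to a pair $(\dot v,d\dot v)$ in $L^2(X)$. Also $\xi/\delta\to0$ in $L^2$. Passing to the limit in the equation $d^*da=f^2v$, we see that $\dot v$ solves the $t$-derivative of the linear problem on $X\setminus x$. Logarithmic cut-offs remove the points $x_i$. So $\dot v\in\mathcal H$, and $\dot v=\partial_tv_t|_{t=0}$ by coercivity.

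By diffeomorphism invariance, our two solutions satisfy
\[
\partial_h\cE_\kappa(\mathcal L_Yh)=0\qquad\text{and}\qquad\partial_h\cE_\kappa(\mathcal L_Yh_2)=0
\]
in their respective metrics. These are integrals over $X_\sigma$ of sums of quadratic forms in $df$, $\kappa(1-f^2)$, $fv$ and $da$. Subtract the two identities and divide by $\delta$. The four fields converge strongly by \eqref{strong}, the first two to zero. Their difference quotients are bounded in $L^2(X_\sigma)$, and those of the last two converge weakly to $\dot v$ and $-d\dot v$.

The limit is thus the derivative of \eqref{force} at $t=0$. Hence the Hessian of $W$ at $x$ vanishes on the unit vector $\hat\zeta$, a contradiction. \qed

\begin{thebibliography}{99}
\small
\bibitem{Ab} A. A. Abrikosov, On the magnetic properties of superconductors of the second group, Soviet Phys. JETP 5 (1957).
\bibitem{AP} R. Alicandro, M. Ponsiglione, Ginzburg--Landau functionals and renormalized energy: a revised $\Gamma$-convergence approach, J. Funct. Anal. 266 (2014).
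\bibitem{Bav} C. Bavard, Disques extr\'emaux et surfaces modulaires, Ann. Fac. Sci. Toulouse Math. 5 (1996).
\bibitem{BMR} H. Brezis, F. Merle, T. Rivi\`ere, Quantization effects for $-\Delta u=u(1-|u|^2)$ in $\R^2$, Arch. Rational Mech. Anal. 126 (1994).
\bibitem{CERS} D. Chouchkov, N. M. Ercolani, S. Rayan, I. M. Sigal, Ginzburg--Landau equations on Riemann surfaces of higher genus, arXiv:1704.03422.
\bibitem{DFK} M. del Pino, P. Felmer, M. Kowalczyk, Minimality and nondegeneracy of degree-one Ginzburg--Landau vortex as a Hardy's type inequality, Int. Math. Res. Not. (2004).
\bibitem{DS} G. Di Fratta, V. V. Slastikov, The triangular Abrikosov constant and the Thomas--Fermi $\Gamma$-limit of rotating Bose--Einstein condensates, arXiv:2611.17543.
\bibitem{Dub} V. N. Dubinin, On the change in harmonic measure under symmetrization, Math. USSR Sb. 52 (1985).
\bibitem{EEK} A. L. Edmonds, J. H. Ewing, R. S. Kulkarni, Regular tessellations of surfaces and $(p,q,2)$-triangle groups, Ann. of Math. 116 (1982).
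\bibitem{ESZ} N. M. Ercolani, I. M. Sigal, J. Zhang, Ginzburg--Landau equations on non-compact Riemann surfaces, arXiv:2203.14179.
\bibitem{FT} L. Fejes T\'oth, Regular Figures, Pergamon Press, 1964.
\bibitem{JS} R. L. Jerrard, H. M. Soner, The Jacobian and the Ginzburg--Landau energy, Calc. Var. Partial Differential Equations 14 (2002).
\bibitem{MM} R. Maldonado, N. S. Manton, Analytic vortex solutions on compact hyperbolic surfaces, arXiv:1502.01990.
\bibitem{Mir} P. Mironescu, Les minimiseurs locaux pour l'\'equation de Ginzburg--Landau sont \`a sym\'etrie radiale, C. R. Acad. Sci. Paris 323 (1996).
\bibitem{MS} C. B. Muratov, T. M. Simon, Rigidity of the Abrikosov lattice, arXiv:2612.10083.
\bibitem{Nagy} \'A. Nagy, Irreducible Ginzburg--Landau fields in dimension 2, J. Geom. Anal. 28 (2018).
\bibitem{O1} OpenAI, Triangular minimality for planar Coulomb renormalized energy, preprint, September 2026.
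\bibitem{O2} OpenAI, Universal optimality of the triangular lattice, preprint, September 2026.
\bibitem{PR} F. Pacard, T. Rivi\`ere, Linear and Nonlinear Aspects of Vortices, Birkh\"auser, 2000.
\bibitem{Qing} J. Qing, Renormalized energy for Ginzburg--Landau vortices on closed surfaces, Math. Z. 225 (1997).
\bibitem{SS} E. Sandier, S. Serfaty, From the Ginzburg--Landau model to vortex lattice problems, Comm. Math. Phys. 313 (2012).
\bibitem{TS} T. Tzaneteas, I. M. Sigal, On Abrikosov lattice solutions of the Ginzburg--Landau equations, arXiv:1112.1897.
\end{thebibliography}

\end{document}
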